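# The Hanf number below the continuum can exceed $\aleph_{\omega_1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is consistent that $2^{\aleph_0}>\aleph_{\omega_1}$ and some $F_\sigma$ graph on the Cantor space has a clique of size $\aleph_{\omega_1}$ but no larger clique. In the same model, a sentence of $L_{\omega_1,\omega}$ has a model of size $\aleph_{\omega_1}$ but none of size $2^{\aleph_0}$. Hence Shelah's conjecture on the Hanf number below the continuum is independent of ZFC, as is the equality $\lambda_{\omega_1}(\aleph_0)=\aleph_{\omega_1}$. More generally, $\lambda_{\omega_1}(\aleph_0)$ can be forced above any given cardinal below the first inaccessible. No large cardinals are used.

## 1. Introduction

A *graph* is a symmetric irreflexive relation, and a *clique* is a set of pairwise adjacent points. Perfect sets are nonempty.

Doležal and Kubiś [2] proved that, for countably many $G_\delta$ relations on a Polish space, an uncountable clique yields a perfect clique. This fails for $F_\sigma$ graphs [9, 3]. How large must a clique in a Borel graph be to guarantee a perfect one?

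### Previous results

Shelah [9] reduced this question to the value of a cardinal $\lambda_{\omega_1}=\lambda_{\omega_1}(\aleph_0)$, defined in Section 2. He proved the following.

* Every Borel graph with a clique of size $\lambda_{\omega_1}$ has a perfect clique.
* If $\lambda<\lambda_{\omega_1}$, then a ccc forcing adds an $F_\sigma$ graph with a clique of size $\lambda$ and no perfect clique.
* Every sentence of $L_{\omega_1,\omega}$ with a model of size $\lambda_{\omega_1}$ has a model of size $2^{\aleph_0}$.
* $\aleph_{\omega_1}\le\lambda_{\omega_1}\le\beth_{\omega_1}$.

He calls "is $\lambda_{\omega_1}(\aleph_0)=\aleph_{\omega_1}$?" the main question left open in [9], whose results go back to 1980/81. It is Question 1.27 in his problem list [10]. Its model-theoretic form is the following.

> **Shelah's conjecture.** If $\aleph_{\omega_1}<2^{\aleph_0}$, then every sentence of $L_{\omega_1,\omega}$ with a model of size $\aleph_{\omega_1}$ has a model of size $2^{\aleph_0}$.

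Both the equality and the conjecture hold after adding many Cohen reals to a model of GCH [9]. Sinapova and Souldatos [11] showed that the analogue with $2^{\aleph_1}$ in place of $2^{\aleph_0}$ can fail, but their sentence always has a model of size continuum. Marangelis [4] extended their work to higher cardinals, and records the consistency of the negation of the conjecture as open. To my knowledge, no model of $\lambda_{\omega_1}>\aleph_{\omega_1}$ was known; see also [7, §2].

### New results

For $\lambda=\aleph_\alpha$, write $\lambda^{+\beta}=\aleph_{\alpha+\beta}$. In the following three theorems, **assume GCH and let $\lambda$ be an uncountable cardinal such that no cardinal $\le\lambda$ is inaccessible.**

**Theorem A.** *A $\sigma$-closed, cofinality-preserving forcing adds a structure of size $\lambda$, in a countable vocabulary, in which every three-element set has finite splitting rank. In the extension, $\lambda_{\omega_1}=\lambda^{+\omega_1}$.*

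**Theorem B.** *Suppose that $\lambda<\chi$ and that both cardinals have uncountable cofinality. There is a cofinality-preserving extension in which $2^{\aleph_0}=\chi$ and:*

1. *some $F_\sigma$ graph on $2^\omega$ has a clique of size $\lambda$ but no larger clique, and hence no perfect clique;*
2. *some sentence of $L_{\omega_1,\omega}$ has a model of size $\lambda$ but no larger model.*

**Theorem C.** *Let $\chi>\lambda^{+\omega_1}$ be regular. There is a cofinality-preserving extension satisfying Martin's axiom and $2^{\aleph_0}=\chi$ in which $\lambda^{+\omega_1}$ is the least $\kappa$ such that every Borel graph on $2^\omega$ with a clique of size $\kappa$ has a perfect clique. The same holds for $F_\sigma$ graphs.*

Take $\lambda=\aleph_{\omega_1}$ and $\chi=\aleph_{\omega_1+1}$ in Theorems A and B. Together with Shelah's consistency result, this gives:

**Corollary.** *If ZFC is consistent, then Shelah's conjecture and the equality $\lambda_{\omega_1}=\aleph_{\omega_1}$ are each independent of ZFC.*

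Replacing $\aleph_{\omega_1}$ by $\aleph_{\omega_2}$, or by the first fixed point of the aleph function, does not make the conjecture provable either.

### The idea

The ZFC constructions pass from $\kappa^+$ to $\kappa$ at the cost of one more variable. This is why their rank grows with the cardinal.

We add two functions, $f$ and $d$. The function $f$ reduces an ordinal that depends on two points to an ordinal of smaller cardinality that depends on three points. The function $d$ recovers the lost variable: it reduces ordinals that depend on three points to ordinals that depend on two, without raising the cardinality. Alternating them gives each triple a finite descent to the natural numbers.

Section 3 turns this descent into a bound on the rank, and Section 4 adds $f$ and $d$. The forcing builds on Baumgartner's method of thinning out at all regular cardinals simultaneously [1]. Schilhan and Weinert [8, Proposition 4.1] used that method to obtain almost disjoint functions like our $f$. The new ingredients are the function $d$, its simultaneous construction with $f$, and the descent argument. Section 5 passes from ranks to graphs. The two lemmas there are essentially Shelah's, and proofs are included for completeness.

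## 2. The splitting rank

Let $M$ be a structure in a countable vocabulary, and let $w\subseteq M$ be finite and nonempty. Shelah's rank ([9, §1], [7, Definition 2.1]) is defined as follows.

* $\operatorname{rk}(w)\ge0$ if no $a\in w$ belongs to a countable set defined by a quantifier-free formula with parameters in $w\setminus\{a\}$.
* $\operatorname{rk}(w)\ge\beta+1$ if, whenever $a\in w$ satisfies a quantifier-free formula $\varphi(x)$ with parameters in $w\setminus\{a\}$, some $a'\notin w$ satisfies $\varphi$ and has $\operatorname{rk}(w\cup\{a'\})\ge\beta$.
* For limit $\delta$, $\operatorname{rk}(w)\ge\delta$ if $\operatorname{rk}(w)\ge\beta$ for all $\beta<\delta$.

If the first clause fails, the rank is $-1$, which counts as finite. The cardinal $\lambda_{\omega_1}$ is the least infinite $\kappa$ such that no structure of size $\kappa$ in a countable vocabulary has its ranks bounded by a countable ordinal.

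Routine inductions give the following facts. The condition $\operatorname{rk}(w)\ge\beta$ is downward closed in $\beta$. Ranks do not increase when $w$ is enlarged, or when $M$ is replaced by a substructure containing $w$. Ranks are unchanged by forcing that preserves $\omega_1$.

The next three results of Shelah are needed only for the exact values in Theorems A and C. See [9, §1], and also [6, §2] and [7, §2].

* **(S1)** The cardinals below $\lambda_{\omega_1}$ are closed under successors and countable suprema.
* **(S2)** In $V$ and in every ccc extension of $V$, we have $\lambda_{\omega_1}\le(\beth_{\omega_1})^V$.
* **(S3)** Every Borel graph on $2^\omega$ with a clique of size $\lambda_{\omega_1}$ has a perfect clique.

## 3. Descent systems

Until the proof of Theorem A, $\lambda$ denotes a **singular** cardinal with no weakly inaccessible cardinal below it. Let $R$ be the set of infinite regular cardinals below $\lambda$, and let $S=R\setminus\{\omega\}$. Thus $S$ is the set of infinite successor cardinals below $\lambda$.

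**Lemma 3.1.** *There is an injective function $g$ on the infinite cardinals below $\lambda$ such that $g(\nu)$ is an ordinal less than $\nu$ for every $\nu$.*

*Proof.* Fix countably many Skolem functions $F_n$, closed under composition, for $(\mathcal H(\lambda^+),\in,\lambda)$. Let $\nu<\lambda$ be an infinite cardinal, and let $N$ be the Skolem hull of the set of ordinals below $\nu$. Let $\gamma\le\lambda$ be the least ordinal in $N$ with $\gamma\ge\nu$. Then $N\cap\gamma=\nu$.

Suppose $\gamma>\nu$. If $\operatorname{cf}\gamma<\gamma$, then $\operatorname{cf}\gamma<\nu$, so $N\cap\gamma$ is cofinal in $\gamma$, which is impossible. If $\gamma=\rho^+$, then $\rho\in N\cap\gamma$, so $\gamma\le\nu$, which is also impossible. Thus $\gamma$ is weakly inaccessible, contrary to our assumption.

So $\nu\in N$, and $\nu=F_n(\bar\alpha)$ for some $n$ and some finite tuple $\bar\alpha$ of ordinals below $\nu$. Let $g(\nu)$ be the Gödel code of one such $(n,\bar\alpha)$. This code determines $\nu$. It is less than $\nu$ because infinite cardinals are closed under Gödel coding. ∎

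Fix such a $g$. For infinite $e<\lambda$ put
$$s(e)=|e|^+,\qquad h(e)=g(|e|),$$
and put $s(e)=h(e)=0$ for finite $e$. For infinite $e$ we have $h(e)<|e|$, and $h(e)$ determines $s(e)$.

**Definition 3.2.** Let $f:\lambda^2\to\lambda$ and $d:\lambda^3\to\lambda$. Write $H(a,b,x)$ for the closure of $\{a,b,x\}$ under $s,h,f,d$. The pair $(f,d)$ is a *descent system* if the following hold.

**(D1)** $f(z,\xi)<|\xi|$ whenever $\xi\ge\omega$, and $d(\kappa,a,x)<\kappa$ whenever $\kappa\in S$.

**(D2)** For $z\ne z'$, the set
$$A(z,z')=\{\xi\in[\omega,\lambda): f(z,\xi)=f(z',\xi)\}$$
is countable.

**(D3)** For $\kappa\in S$, $a\ne a'$ and $b\ne b'$, the set
$$B(\kappa,a,a',b,b')=\bigcup_x\big(H(a,b,x)\cap\kappa\big)$$
is countable, where the union is over all $x<\lambda$ such that
$$d(\kappa,a,x)=d(\kappa,a',x)\quad\text{and}\quad d(\kappa,b,x)=d(\kappa,b',x).$$

**Theorem 3.3.** *If there is a descent system on $\lambda$, then there is a structure on $\lambda$, in a countable vocabulary, in which every three-element set has finite rank. All ranks in this structure are at most $\omega+1$, so $\lambda<\lambda_{\omega_1}$.*

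*Proof.* Let $M$ have universe $\lambda$ and the following constants and functions:

* a constant for each $n<\omega$;
* the functions $s,h,f,d$;
* a unary function sending $h(e)$ to $s(e)$ for every infinite $e$;
* binary functions $A_n$ and five-place functions $B_n$, for $n<\omega$, such that $A(z,z')\subseteq\{A_n(z,z'):n<\omega\}$ for $z\ne z'$, and likewise for $B$.

Write $\operatorname{cl}(Y)$ for the substructure generated by $Y$. The definition of rank has two immediate consequences.

**(I)** If $\operatorname{rk}(w)\ge0$ and $a\in w$, then $a\notin\operatorname{cl}(w\setminus\{a\})$.

**(II)** Suppose that $\operatorname{rk}(w)\ge m+1$ and that $a\in w$ satisfies a quantifier-free formula with parameters in $\operatorname{cl}(w\setminus\{a\})$. Then some $a'\notin w$ satisfies this formula and has $\operatorname{rk}(w\cup\{a'\})\ge m$.

Suppose, towards a contradiction, that a three-element set $t=\{t_0,t_1,t_2\}$ has rank at least $\omega$. For finite $w\supseteq t$ put
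$$\operatorname{core}(w)=\bigcap_{i<3}\operatorname{cl}(w\setminus\{t_i\}).$$
This is a substructure of $M$, and it increases with $w$.

Call a finite set $Y\subseteq\lambda$ *absorbable* if for every $m<\omega$ there is a finite $w\supseteq t$ with $\operatorname{rk}(w)\ge m$ and $Y\subseteq\operatorname{core}(w)$. The empty set is absorbable, and subsets of absorbable sets are absorbable. By (I), $\{t_0\}$ is not absorbable.

We prove three rules for enlarging an absorbable set $Y$.

**Rule 0.** *If $e\in\operatorname{cl}(Y)$, then $Y\cup\{e\}$ is absorbable.*

This holds because cores are substructures.

**Rule 1.** *Let $\{i,j,k\}=\{0,1,2\}$ and $\kappa\in Y\cap S$. Suppose that $\xi=d(\kappa,t_i,t_j)$ is infinite and that $\eta=f(t_k,\xi)$ belongs to $Y$. Then $Y\cup\{\xi\}$ is absorbable.*

Given $m$, take $w\supseteq t$ with $\operatorname{rk}(w)\ge m+1$ and $Y\subseteq\operatorname{core}(w)$. The elements $\kappa,t_i,t_j,\eta$ lie in $\operatorname{cl}(w\setminus\{t_k\})$, and hence so does $\xi$.

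By (II), there is $z\notin w$ such that $f(z,\xi)=\eta$ and $w'=w\cup\{z\}$ has rank at least $m$. Then
$$\xi\in A(t_k,z)\subseteq\operatorname{cl}(\{t_k,z\}).$$
So $\xi$ also lies in $\operatorname{cl}(w'\setminus\{t_i\})$ and in $\operatorname{cl}(w'\setminus\{t_j\})$. Thus $Y\cup\{\xi\}\subseteq\operatorname{core}(w')$.

**Rule 2.** *Let $\kappa\in Y\cap S$, and suppose that $\xi_{ij}=d(\kappa,t_i,t_j)$ belongs to $Y$ for all $i\ne j$. Then $Y\cup\{e\}$ is absorbable for every $e\in H(t_0,t_1,t_2)\cap\kappa$.*

Given $m$, take $w\supseteq t$ with $\operatorname{rk}(w)\ge m+3$ and $Y\subseteq\operatorname{core}(w)$. For each $i<3$, the element $t_i$ satisfies
$$\bigwedge_{k\ne i} d(\kappa,x,t_k)=\xi_{ik},$$
and the parameters of this formula lie in $\operatorname{cl}(w\setminus\{t_i\})$. Apply (II) three times in succession. We obtain new elements $t'_0,t'_1,t'_2$ such that $w'=w\cup\{t_0',t_1',t_2'\}$ has rank at least $m$ and
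$$d(\kappa,t_i',t_k)=d(\kappa,t_i,t_k)\qquad(i\ne k).$$

Fix $k<3$, and let $i,j$ be the other two indices. Taking $x=t_k$ in (D3) gives
$$e\in B(\kappa,t_i,t_i',t_j,t_j')\subseteq\operatorname{cl}(w'\setminus\{t_k\}).$$
Since $k$ was arbitrary, $Y\cup\{e\}\subseteq\operatorname{core}(w')$.

**The descent.** We prove the following by induction on the ordinal $e\in H(t_0,t_1,t_2)$:

> For every absorbable $Y$, the set $Y\cup\{e\}$ is absorbable.

For finite $e$, use Rule 0. Let $e$ be infinite, and put $\kappa=s(e)$. We enlarge $Y$ in three steps, keeping it absorbable. Every ordinal added belongs to $H(t_0,t_1,t_2)$.

1. Since $h(e)<e$, the induction hypothesis lets us add $h(e)$. Then add $\kappa$ by Rule 0.
2. For each pair $i\ne j$, consider $\xi=d(\kappa,t_i,t_j)<\kappa$. If $\xi$ is finite, add it by Rule 0. Otherwise let $k$ be the third index. Since $f(t_k,\xi)<|\xi|\le|e|\le e$, the induction hypothesis lets us add $f(t_k,\xi)$. Then add $\xi$ by Rule 1.
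3. Since $e<\kappa$, add $e$ by Rule 2.

This completes the induction. Taking $Y=\emptyset$ and $e=t_0$ shows that $\{t_0\}$ is absorbable, a contradiction.

So every triple has finite rank. By the successor clause of the definition, pairs have rank at most $\omega$ and singletons have rank at most $\omega+1$. Larger sets have finite rank because they contain triples. ∎

## 4. Forcing a descent system

Assume GCH, and keep $\lambda,R,S,s,h$ as above. Stronger conditions are smaller.

For a sequence of sets $\langle D_\mu:\mu\in R\rangle$, write $D_{<\mu}=\bigcup_{\nu\in R\cap\mu}D_\nu$. Every member of $R$ is $\omega$ or a successor cardinal. Hence:
$$\text{if $|D_\nu|\le\nu$ for all $\nu\in R$, then $|D_{<\mu}|<\mu$ for all $\mu\in R$.}\tag{1}$$

A condition will have one layer for each $\mu\in R$. The layer at $\mu$ gives $\mu$ candidates for each of $\mu$ many values of $f$ and $d$. Lower layers narrow the choices made by higher layers.

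### 4.1. Variables and layers

There are two kinds of *variables*. Each variable $v$ has a bound $\beta(v)$.

* An *$f$-variable* is a pair $v=(z,\xi)$ with $z<\lambda$ and $\omega\le\xi<\lambda$. Its bound is $|\xi|$. It is *active at* $\mu\in R$ if $\mu\le\xi$.
* A *$d$-variable* is a triple $v=(\kappa,a,x)\in S\times\lambda^2$. Its bound is $\kappa$. It is *active at* $\mu\in R$ if $\mu<\kappa$.

If $v$ is active at $\mu$, then it is active at all lower levels and $\beta(v)\ge\mu$. If $v$ is not active at $\mu$, then $\beta(v)\le\mu$. A tuple is *over* $D$ if all its coordinates lie in $D$.

A *$\mu$-layer* is a pair $L=(D,X)$ such that:

* $\mu\subseteq D\subseteq\lambda$, $|D|=\mu$, and $D$ is closed under $s$ and $h$;
* $X$ assigns to each variable $v$ over $D$ that is active at $\mu$ a set $X(v)\subseteq D\cap\beta(v)$ of size $\mu$.

For $a,b,x\in D$, let $H^L(a,b,x)$ be the least set that includes $\mu\cup\{a,b,x\}$, is closed under $s$ and $h$, and includes $X(v)$ for every variable $v$ over it that is active at $\mu$. It is a subset of $D$.

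There are also two kinds of *keys*, corresponding to (D2) and (D3). Each key $K$ over $D$ has a *trace* $T^L(K)\subseteq D$.

* An *$f$-key* is a pair $K=(z,z')$ with $z\ne z'$. Its trace is
$$T^L(K)=\{\xi\in D\setminus\mu: X(z,\xi)\cap X(z',\xi)\ne\emptyset\}.$$
* A *$d$-key* is a tuple $K=(\kappa,a,a',b,b')$ with $\kappa\in S$, $a\ne a'$ and $b\ne b'$. If $\kappa\le\mu$, its trace is empty. If $\kappa>\mu$, say that $x\in D$ *triggers* $K$ if
$$X(\kappa,a,x)\cap X(\kappa,a',x)\ne\emptyset\quad\text{and}\quad X(\kappa,b,x)\cap X(\kappa,b',x)\ne\emptyset.$$
The trace $T^L(K)$ is then the union of the sets $H^L(a,b,x)\cap\kappa$ over all $x$ that trigger $K$.

For $\mu$-layers $L=(D,X)$ and $L'=(D',X')$, write $L\sqsubseteq L'$ if
$$D\subseteq D',\qquad X\subseteq X',\qquad T^{L'}(K)=T^L(K)\ \text{ for every key $K$ over $D$}.$$
Here $X\subseteq X'$ means that $X'$ extends $X$ as a function.

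The first two requirements already imply that $H^{L'}(a,b,x)=H^L(a,b,x)$ for $a,b,x\in D$, and that $T^L(K)\subseteq T^{L'}(K)$ for keys over $D$. The union of a $\sqsubseteq$-increasing chain of at most $\mu$ many $\mu$-layers is a $\mu$-layer and a $\sqsubseteq$-upper bound of the chain. Indeed, each element of a trace in the union already appears in that trace in some member of the chain.

### 4.2. Conditions

A condition $p\in\mathbb P$ is a sequence of $\mu$-layers $L^p_\mu=(D^p_\mu,X^p_\mu)$, for $\mu\in R$, such that whenever $\mu<\theta$ are in $R$:

* $D^p_\mu\subseteq D^p_\theta$;
* $X^p_\mu(v)\subseteq X^p_\theta(v)$ for every $v$ over $D^p_\mu$ that is active at $\theta$.

We call these requirements *coherence*. Write $H^p_\mu$ and $T^p_\mu$ for the hulls and traces of $L^p_\mu$.

Put $q\le p$ if $L^p_\mu\sqsubseteq L^q_\mu$ for all $\mu\in R$. Put $q\le_\theta p$ if, in addition, $L^q_\mu=L^p_\mu$ for all $\mu<\theta$. Note that $|\mathbb P|\le2^\lambda=\lambda^+$. We show after Lemma 4.2 that $\mathbb P$ is nonempty.

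**Lemma 4.1.** *Let $\theta\in R$.*

1. *Every $\le_\theta$-decreasing sequence of length less than $\theta^+$ has a $\le_\theta$-lower bound. In particular, $\mathbb P$ is $\sigma$-closed.*
2. *Suppose $q\le p$. Let $r$ have the layers of $p$ below $\theta$ and the layers of $q$ at and above $\theta$. Then $r$ is a condition and $r\le_\theta p$.*
3. *If $\mu<\theta$ and $K$ is a key over $D^p_\mu$, then $T^p_\mu(K)\subseteq\theta\cup T^p_\theta(K)$.*

*Proof.* For part 1, take unions at each level.

For part 2, let $\mu<\theta\le\nu$. Then $D^p_\mu\subseteq D^q_\mu\subseteq D^q_\nu$. If $v$ is over $D^p_\mu$ and active at $\nu$, then $X^p_\mu(v)=X^q_\mu(v)\subseteq X^q_\nu(v)$. So $r$ is coherent.

For part 3, let $v$ be over $D^p_\mu$ and active at $\mu$. Then
$$X^p_\mu(v)\subseteq X^p_\theta(v)\ \text{ if $v$ is active at $\theta$},\qquad X^p_\mu(v)\subseteq\theta\ \text{ otherwise}.\tag{2}$$
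Hulls at level $\theta$ include $\theta$, so (2) gives $H^p_\mu(a,b,x)\subseteq H^p_\theta(a,b,x)$.

If $K$ is an $f$-key and $\xi\in T^p_\mu(K)\setminus\theta$, then the two relevant variables are active at $\theta$, so $\xi\in T^p_\theta(K)$. Now let $K$ be a $d$-key with first coordinate $\kappa$. If $\kappa\le\theta$, its trace is a subset of $\theta$. If $\kappa>\theta$, every trigger at level $\mu$ is a trigger at level $\theta$, and the inclusion of hulls finishes the proof. ∎

### 4.3. Amalgamation

**Lemma 4.2.** *Let $p,q\in\mathbb P$ and $\theta\in R$. Assume:*

* **(a)** *$L^p_\mu\sqsubseteq L^q_\mu$ for all $\mu\ge\theta$;*
* **(b)** *$D^p_\mu\cap\theta=D^q_\mu\cap\theta$ for all $\mu<\theta$;*
* **(c)** *for all $\mu<\theta$, the functions $X^p_\mu,X^q_\mu$ agree on their common domain, and $T^p_\mu(K)=T^q_\mu(K)$ for all keys $K$ over $D^p_\mu\cap D^q_\mu$.*

*Then for every $\alpha<\lambda$ there is $r\le p,q$ with $\alpha\in D^r_\omega$.*

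*Proof.* By (a), the agreements in (c) hold at every level. Put $D^*_\mu=D^p_\mu\cup D^q_\mu$.

Let $v$ be active at $\mu$. Call $v$ *old at $\mu$* if it is over $D^p_\mu$ or over $D^q_\mu$, and *new at $\mu$* otherwise. If $v$ is old at $\mu$, let $X^*_\mu(v)\subseteq D^*_\mu$ be the set assigned to it by $p$ or $q$.

If $v$ is old at $\mu$ and active at $\nu>\mu$, then it is old at $\nu$ and $X^*_\mu(v)\subseteq X^*_\nu(v)$. So the levels at which $v$ is new form an initial segment of $R$.

**Step 1: available candidates.** Assign to each variable $v$ a set $\Pi(v)\subseteq\beta(v)$ as follows.

* **(i)** If $v$ is old at some level, let $\nu$ be the least such level and put $\Pi(v)=X^*_\nu(v)\setminus D^*_{<\nu}$.
* **(ii)** If $v=(\kappa,a,x)$ is never old, put $\Pi(v)=\kappa\setminus D^*_{<\kappa}$.
* **(iii)** If $v=(z,\xi)$ is never old, put $\Pi(v)=|\xi|$.

Suppose that $v$ is new at $\mu$. By (1), $|\Pi(v)|\ge\mu$. In cases (i) and (ii) we also have $\Pi(v)\cap D^*_\mu=\emptyset$.

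**Step 2: the construction.** By recursion on $\mu\in R$, choose a set $E_\mu\subseteq\lambda$ of size $\mu$ such that:

* $E_{<\mu}\cup D^*_\mu\cup\mu\cup\{\alpha\}\subseteq E_\mu$;
* $E_\mu$ is closed under $s$ and $h$;
* $|\Pi(v)\cap E_\mu|=\mu$ for every $v$ over $E_\mu$ that is new at $\mu$.

Such a set is obtained by closing off in $\omega$ steps.

For the variables $v$ over $E_\mu$ that are new at $\mu$, choose pairwise disjoint sets
$$Z_\mu(v)\subseteq\Pi(v)\cap(E_\mu\setminus E_{<\mu}),\qquad |Z_\mu(v)|=\mu.$$
A recursion of length $\mu$ does this: there are at most $\mu$ such variables, and by (1) each set on the right has size $\mu$. Sets chosen at different levels are automatically disjoint.

Define $r$ by $D^r_\mu=E_\mu$ and, for $v$ over $E_\mu$ and active at $\mu$,
$$X^r_\mu(v)=\begin{cases}X^*_\mu(v)&\text{if $v$ is old at $\mu$},\\[2pt] \bigcup\{Z_\nu(v):\nu\in R,\ \nu\le\mu,\ v\text{ is over }E_\nu\}&\text{if $v$ is new at $\mu$}.\end{cases}$$
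Each $L^r_\mu$ is a $\mu$-layer. Coherence between levels $\mu<\nu$ is clear for a variable that is old at both or new at both. If $v$ is new at $\mu$ and old at $\nu$, then $X^r_\mu(v)\subseteq\Pi(v)\subseteq X^*_\nu(v)$. So $r$ is a condition.

At each level $\mu$, the construction has two properties.

* **(N1)** Distinct new variables receive disjoint sets.
* **(N2)** A new variable falling under (i) or (ii) receives a set disjoint from the sets of all old variables.

**Step 3: no trace grows.** Let $o$ be one of $p,q$, and let $o'$ be the other. Fix $\mu\in R$ and a key $K$ over $D^o_\mu$. We must show that $T^r_\mu(K)\subseteq T^o_\mu(K)$.

*Case 1: $K=(\kappa,a,a',b,b')$.* We may assume $\kappa>\mu$. Let $x$ trigger $K$ in $L^r_\mu$. No $d$-variable falls under (iii). So, by (N1) and (N2), all four variables
$$(\kappa,a,x),\quad(\kappa,a',x),\quad(\kappa,b,x),\quad(\kappa,b',x)$$
are old at $\mu$.

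If $x\in D^o_\mu$, then $x$ triggers $K$ in $L^o_\mu$ and contributes the same set there. Otherwise all four variables are over $D^{o'}_\mu$. Then $K$ is over both domains and $x$ triggers it in $L^{o'}_\mu$. Hence
$$H^r_\mu(a,b,x)\cap\kappa=H^{o'}_\mu(a,b,x)\cap\kappa\subseteq T^{o'}_\mu(K)=T^o_\mu(K).$$

*Case 2: $K=(z,z')$.* Let $\xi\in T^r_\mu(K)$. If $\xi\in D^o_\mu$, then $\xi\in T^o_\mu(K)$. So assume $\xi\notin D^o_\mu$.

By (N1), one of $(z,\xi)$ and $(z',\xi)$ is old at $\mu$, say $(z',\xi)$. Then $z',\xi\in D^{o'}_\mu$. If also $z\in D^{o'}_\mu$, then $\xi\in T^{o'}_\mu(K)=T^o_\mu(K)$, as required.

It remains to rule out the situation
$$z\in D^o_\mu\setminus D^{o'}_\mu,\qquad \xi\in D^{o'}_\mu\setminus D^o_\mu.$$
Here $v=(z,\xi)$ is new at $\mu$. Neither domain includes the other, so $\mu<\theta$ by (a). Then $\xi\ge\theta$ by (b), so $v$ is active at $\theta$. Since $D^*_\mu\subseteq D^q_\theta$, the variable $v$ is old at $\theta$, and therefore falls under (i). By (N2), the sets $X^r_\mu(z,\xi)$ and $X^r_\mu(z',\xi)$ are disjoint. This contradicts $\xi\in T^r_\mu(K)$.

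Thus $r\le p,q$. ∎

Steps 1 and 2, run with $D^*_\mu=\emptyset$ and no old variables, produce a condition. So $\mathbb P\neq\emptyset$. Taking $p=q$ in the lemma shows that
$$\{r\in\mathbb P:\alpha\in D^r_\omega\}\ \text{ is dense for each }\alpha<\lambda.\tag{3}$$

### 4.4. Preservation of cofinalities

**Lemma 4.3.** *Let $\theta\in S$, and let $\langle q_i:i<\theta^+\rangle$ be conditions such that $L^{q_i}_\mu\sqsubseteq L^{q_j}_\mu$ whenever $i<j$ and $\mu\ge\theta$. Then $q_i$ and $q_j$ are compatible for some $i<j$.*

*Proof.* By (1), the sets $D^{q_i}_{<\theta}$ have size less than $\theta$. By GCH, $\theta^{<\theta}=\theta$. So there is $I\subseteq\theta^+$ of size $\theta^+$ on which these sets form a $\Delta$-system, with root $U$. Let $i_0=\min I$ and $W=D^{q_{i_0}}_\theta$. Then $|W|=\theta$ and $\theta\cup U\subseteq W$.

For each $i\in I$, record the following sets for every $\mu\in R\cap\theta$:

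* $D^{q_i}_\mu\cap W$;
* $X^{q_i}_\mu(v)$, for each $v$ over $U\cap D^{q_i}_\mu$ that is active at $\mu$;
* $T^{q_i}_\mu(K)$, for each key $K$ over $U\cap D^{q_i}_\mu$.

All these sets are subsets of $W$. Indeed, by (2), $X^{q_i}_\mu(v)$ is included either in $\theta$ or in $X^{q_i}_\theta(v)=X^{q_{i_0}}_\theta(v)\subseteq W$. By Lemma 4.1(3),
$$T^{q_i}_\mu(K)\subseteq\theta\cup T^{q_i}_\theta(K)=\theta\cup T^{q_{i_0}}_\theta(K)\subseteq W.$$

Each record is therefore a partial function from a fixed set of size less than $\theta$ into $[W]^{<\theta}$. There are at most $\theta$ records. Choose $i<j$ in $I$ with the same record. For $\mu<\theta$ we have $D^{q_i}_\mu\cap D^{q_j}_\mu\subseteq U$. So $q_i$ and $q_j$ satisfy (a)–(c) of Lemma 4.2. ∎

**Lemma 4.4.** *$\mathbb P$ preserves cofinalities, and hence cardinals.*

*Proof.* Fix $\theta\in S$, a condition $p$, and a dense open set $\mathcal D$. We claim that there are $p'\le_\theta p$ and a subset of $\mathcal D$ of size at most $\theta$ that is predense below $p'$.

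Build a $\le_\theta$-decreasing sequence $\langle p_i\rangle$ with $p_0=p$, together with conditions $q_i\in\mathcal D$. At stage $i<\theta^+$, stop if $\{q_j:j<i\}$ is predense below $p_i$. Otherwise choose $q_i\le p_i$ in $\mathcal D$ that is incompatible with every earlier $q_j$. Let $p_{i+1}$ have the layers of $p$ below $\theta$ and the layers of $q_i$ at and above $\theta$. At limit stages take $\le_\theta$-lower bounds. Lemma 4.1 justifies these steps.

For $i<j$ and $\mu\ge\theta$ we have
$$L^{q_i}_\mu=L^{p_{i+1}}_\mu\sqsubseteq L^{p_j}_\mu\sqsubseteq L^{q_j}_\mu.$$
The $q_i$ are pairwise incompatible, so by Lemma 4.3 the construction stops before stage $\theta^+$. This proves the claim.

Given a name for a function from $\theta$ to the ordinals, apply the claim successively to the $\theta$ dense open sets that decide its values. Use Lemma 4.1(1) at limit stages and at the end. It follows that the range of any such function in the extension is covered by a ground-model set of ground-model size at most $\theta$.

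Suppose that a regular cardinal $\rho$ of $V$ acquires cofinality $\theta<\rho$. Then $\theta$ is regular in $V$, and $\theta>\omega$ by $\sigma$-closure. Since $|\mathbb P|\le\lambda^+$, we have $\rho\le\lambda^+$. As $\lambda$ is singular, it follows that $\theta\in S$. The covering property now gives a cofinal subset of $\rho$ of size at most $\theta$ in $V$, a contradiction. ∎

### 4.5. The generic functions

**Lemma 4.5.** *$\mathbb P$ adds a descent system on $\lambda$.*

*Proof.* Let $G$ be generic. By Lemma 4.4, $R,S,s,h$ keep their stated properties in $V[G]$.

Every variable $v$ is active at $\omega$. By (3), it is over $D^p_\omega$ for some $p\in G$, and $X^p_\omega(v)$ does not depend on the choice of $p$. Define the value of $f$ or $d$ at $v$ to be $\min X^p_\omega(v)$. Give $f$ and $d$ the value $0$ at all other arguments. Then (D1) holds.

For $q\in G$ and $a,b,x\in D^q_\omega$, the set $H^q_\omega(a,b,x)$ is closed under $s,h,f,d$. It therefore includes $H(a,b,x)$.

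Let $K$ be a key, and fix $p\in G$ such that $K$ is over $D^p_\omega$.

Suppose that $K=(z,z')$ and $\xi\in A(z,z')$. Choose $q\le p$ in $G$ with $\xi\in D^q_\omega$. Then $\xi\in T^q_\omega(K)=T^p_\omega(K)$.

Suppose that $K=(\kappa,a,a',b,b')$ and that $x$ satisfies the two equations in (D3). Choose $q\le p$ in $G$ with $x\in D^q_\omega$. Then $x$ triggers $K$ in $L^q_\omega$, so
$$H(a,b,x)\cap\kappa\subseteq T^q_\omega(K)=T^p_\omega(K).$$

In both cases $T^p_\omega(K)$ is countable. This proves (D2) and (D3). ∎

**Proof of Theorem A.** Let $\lambda$ now be as in the introduction. Apply Lemmas 4.1, 4.4 and 4.5 and Theorem 3.3 to the singular cardinal $\lambda^{+\omega}$. Any substructure of size $\lambda$ of the resulting structure is as required. In particular, $\lambda<\lambda_{\omega_1}$ in $V[G]$.

By (S1), $\lambda^{+\omega_1}\le\lambda_{\omega_1}$. The forcing has size at most $\lambda^{+(\omega+1)}$, so GCH still holds from that cardinal on. Hence $\beth_{\omega_1}\le\lambda^{+\omega_1}$ in $V[G]$. By (S2),
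$$\lambda_{\omega_1}=\beth_{\omega_1}=\lambda^{+\omega_1}\quad\text{in }V[G].\qquad∎$$

## 5. Graphs and infinitary sentences

The next two lemmas are versions of [9, Theorem 1.13 and Fact 1.16]. We use Mycielski's theorem [5]: if $Y$ is a perfect Polish space and $N\subseteq Y^2$ is meager, then there is a Cantor set $C\subseteq Y$ such that $(y,y')\notin N$ for all distinct $y,y'\in C$.

**Lemma 5.1.** *Let $\aleph_0\le\lambda<\lambda_{\omega_1}$. There are a ccc forcing $\mathbb Q$ of size $\lambda$ and a family of $\lambda$ dense sets such that any filter meeting them yields an $F_\sigma$ graph on $2^\omega$ with a clique of size $\lambda$ and no perfect clique.*

*Proof.* Fix a structure on $\lambda$ whose ranks are bounded by a countable ordinal. Write $\bar a[i/a']$ for the tuple obtained from $\bar a$ by replacing $a_i$ with $a'$. The rank of a tuple is the rank of its range.

**Labels.** We assign a label $\tau(\bar a)$ to each nonempty injective finite tuple $\bar a$. Let $\rho=\operatorname{rk}(\bar a)$.

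If $\rho\ge0$, choose an index $i$ and a parameter-free quantifier-free formula $\varphi$, true of $\bar a$, which witness that the rank is not at least $\rho+1$. Put $\tau(\bar a)=(\rho,i,\varphi,0)$.

If $\rho=-1$, choose $i$ and such a formula $\varphi$ for which $\{a':\varphi(\bar a[i/a'])\}$ is countable. Put $\tau(\bar a)=(-1,i,\varphi,m)$, where $m$ is the position of $a_i$ in a fixed enumeration of this set. The enumeration depends only on the set.

There are countably many labels, and they have the following property.

**(†)** If $i$ is the index recorded in $\tau(\bar a)$, $a'\notin\bar a$, and $\tau(\bar a[i/a'])=\tau(\bar a)$, then $\operatorname{rk}(\bar a^\frown a')<\operatorname{rk}(\bar a)$.

When $\rho=-1$, the hypothesis of (†) never holds.

**The forcing.** A condition is $p=(u^p,n^p,\eta^p,c^p)$, where $u^p\subseteq\lambda$ is finite, $n^p<\omega$, $\eta^p:u^p\to2^{n^p}$ is injective, and $c^p:[u^p]^2\to n^p$.

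Put $q\le p$ if $u^p\subseteq u^q$, $n^p\le n^q$, $c^p\subseteq c^q$, each $\eta^p(a)$ is an initial segment of $\eta^q(a)$, and the following holds.

**(‡)** Let $\bar a$ be an injective tuple of length at least two from $u^q$, all of whose pairs have $c^q$-color less than $n^p$. Then there is an injective tuple $\bar b$ from $u^p$ such that, for all $i\ne j$,
$$\eta^p(b_i)=\eta^q(a_i){\restriction}n^p,\qquad c^p\{b_i,b_j\}=c^q\{a_i,a_j\},\qquad\tau(\bar b)=\tau(\bar a).$$

This relation is a partial order.

The sets $\{p:a\in u^p,\ n^p\ge m\}$, for $a<\lambda$ and $m<\omega$, are dense. To increase $n^p$ by one, append $0$ to all strings. To add a point at the same time, give it a string ending in $1$ and give all new pairs the color $n^p$.

By the $\Delta$-system lemma, any uncountable set of conditions contains two conditions $p,q$ with $n^p=n^q=n$ and a bijection $u^p\to u^q$ that fixes $u^p\cap u^q$ pointwise and preserves $\eta$, $c$ and $\tau$. On $u^p\cup u^q$, append $0$ to the strings of $u^p$ and $1$ to those of $u^q\setminus u^p$, and give all new pairs the color $n$. A tuple all of whose colors are less than $n$ lies in $u^p$ or in $u^q$. Using the bijection, we see that (‡) holds over both $p$ and $q$. So $\mathbb Q$ is ccc.

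**The graph.** Let $J$ be a filter meeting these dense sets. It gives distinct reals $x_a\in2^\omega$, for $a<\lambda$, and a coloring $c:[\lambda]^2\to\omega$. Let $F_k$ be the closure of
$$\{(x_a,x_b):a\ne b,\ c\{a,b\}=k\},$$
and put $\Gamma=\bigcup_kF_k$. By (‡), each $F_k$ misses the diagonal. Thus $\Gamma$ is an $F_\sigma$ graph, and $\{x_a:a<\lambda\}$ is a clique.

**There is no perfect clique.** Suppose that $C$ is one. For distinct $y,y'\in C$, let $k(y,y')$ be the least $k$ with $(y,y')\in F_k$. The boundaries in $C^2$ of the closed sets $F_k\cap C^2$ are nowhere dense. By Mycielski's theorem, we may shrink $C$ so that $k$ is locally constant on pairs of distinct points.

Let $\bar y$ be an injective tuple from $C$ of length at least two. Call $p\in J$ *large for* $\bar y$ if $n^p>k(y_i,y_j)$ for all $i\ne j$. For such $p$ there is a unique injective tuple $\bar b=\bar y^{\,p}$ from $u^p$ with
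$$\eta^p(b_i)=y_i{\restriction}n^p,\qquad c^p\{b_i,b_j\}=k(y_i,y_j).$$
To see this, approximate $(y_i,y_j)$ to length $n^p$ by a pair $(x_a,x_{a'})$ of color $k(y_i,y_j)$. Apply (‡) to an extension of $p$ in $J$ that contains $a$ and $a'$. Since $\eta^p$ is injective, the elements obtained from different pairs $i,j$ agree.

By (‡) and the directedness of $J$, the label $\tau(\bar y^{\,p})$ is the same for all large $p$. Call it $\tau(\bar y)$.

Let $i$ be the index recorded in $\tau(\bar y)$, and fix $p$ large for $\bar y$. Choose $y'\in C$ outside $\bar y$ and so close to $y_i$ that $y'{\restriction}n^p=y_i{\restriction}n^p$ and $k(y',y_j)=k(y_i,y_j)$ for all $j\ne i$. Then $\tau(\bar y[i/y'])=\tau(\bar y)$.

Now take $q$ large for $\bar y^\frown y'$, and write $(\bar y^\frown y')^q=\bar b^\frown b'$. We have $\tau(\bar b[i/b'])=\tau(\bar b)=\tau(\bar y)$. By (†), the rank recorded in $\tau(\bar y^\frown y')$ is smaller than the rank recorded in $\tau(\bar y)$. Repeating this step gives an infinite decreasing sequence of ranks, a contradiction. ∎

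**Lemma 5.2.** *Let $\Gamma$ be a Borel graph on $2^\omega$ with no perfect clique, and let $\mathfrak c$ be the ground-model continuum. After adding any number of Cohen reals, the graph with the same Borel code has no clique of size $\mathfrak c^+$.*

*Proof.* Suppose that $p$ forces $\dot x_i$, for $i<\mathfrak c^+$, to be pairwise adjacent. Each $\dot x_i$ is a ground-model Borel function of the Cohen reals indexed by a countable set $I_i$, which we take to include the support of $p$.

Apply the $\Delta$-system lemma and count Borel functions. We obtain $i\ne j$ and a single Borel function $\Phi$ such that $p$ forces
$$\dot x_i=\Phi(\dot u,\dot y),\qquad\dot x_j=\Phi(\dot u,\dot y').$$
Here $\dot u,\dot y,\dot y'$ list the Cohen reals indexed by $I_i\cap I_j$, $I_i\setminus I_j$ and $I_j\setminus I_i$. The last two lists have the same length, which is nonzero since $p$ forces $\dot x_i\ne\dot x_j$.

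In the ground model, therefore, $(\Phi(u,y),\Phi(u,y'))\in\Gamma$ for comeagerly many $(u,y,y')$ with $u$ in the open set determined by $p$. By the Kuratowski–Ulam theorem, fix $u$ for which this holds for comeagerly many $(y,y')$. By Mycielski's theorem, it holds for all distinct $y,y'$ in some Cantor set $C$.

Since $\Gamma$ is irreflexive, $\Phi(u,\cdot)$ is injective on $C$. The image of $C$ is an uncountable analytic clique, so it contains a perfect clique. This is a contradiction. ∎

**Proof of Theorem B.** Start with the extension $V[G]$ of Theorem A. It has no new countable sequences of ordinals, so $\lambda^{\aleph_0}=\lambda$ and $\chi^{\aleph_0}=\chi$ there.

Force with the poset $\mathbb Q$ of Lemma 5.1. Now $2^{\aleph_0}=\lambda$, and there is an $F_\sigma$ graph $\Gamma=\bigcup_kF_k$ with a clique of size $\lambda$ and no perfect clique. Then add $\chi$ Cohen reals. In the final model $2^{\aleph_0}=\chi$, the clique of size $\lambda$ remains a clique, and by Lemma 5.2 there is no clique of size $\lambda^+$. This proves part 1.

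For part 2, use unary predicates $P_n$, $n<\omega$. For $\sigma\in2^n$, let $\varphi_\sigma(x)$ say that, for each $m<n$, $P_m(x)$ holds exactly when $\sigma(m)=1$. Let
$$F_{k,n}=\{(y{\restriction}n,\ y'{\restriction}n):(y,y')\in F_k\},$$
and let $\psi$ be the sentence
$$\forall x\,\forall x'\ \Big(x\ne x'\ \to\ \bigvee_{k<\omega}\ \bigwedge_{n<\omega}\ \bigvee_{(\sigma,\sigma')\in F_{k,n}}\big(\varphi_\sigma(x)\wedge\varphi_{\sigma'}(x')\big)\Big).$$
The predicates assign a real to each element of a structure. The sentence $\psi$ says that distinct elements receive $\Gamma$-adjacent reals, which are in particular distinct. So the sizes of the models of $\psi$ are exactly the sizes of the nonempty cliques of $\Gamma$. ∎

**Proof of Theorem C.** In the extension $V[G]$ of Theorem A we have $\chi^{<\chi}=\chi$. Force Martin's axiom and $2^{\aleph_0}=\chi$ by the usual ccc iteration.

Ranks of structures from $V[G]$ are unchanged, so $\lambda_{\omega_1}\ge\lambda^{+\omega_1}$ still holds. Equality follows from (S2), applied over $V[G]$. By (S3), every Borel graph with a clique of size $\lambda^{+\omega_1}$ has a perfect clique. For each infinite $\kappa<\lambda^{+\omega_1}$, Martin's axiom and Lemma 5.1 give an $F_\sigma$ graph with a clique of size $\kappa$ and no perfect clique. ∎

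## 6. Remaining questions

The absence of inaccessible cardinals is used in Lemma 3.1 and in (1). I do not know whether Theorem A holds for every $\lambda$.

The descent uses three points. I do not know whether every two-element set can be given finite rank in a structure of size $\aleph_{\omega_1}$. The argument also leaves open Shelah's companion question [10, Question 1.28]: must a Borel subset of the plane that contains an $\aleph_{\omega_1}\times\aleph_{\omega_1}$ rectangle contain a perfect rectangle?
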